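\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Mtheorem}{Theorem}
\renewcommand{\theMtheorem}{\Alph{Mtheorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hod}{\mathsf{Hod}}
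\newcommand{\NE}{\mathsf{NE}}
\newcommand{\Eu}{\mathsf{Eu}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\sv}{\mathsf v}
\newcommand{\sa}{\mathsf a}
\newcommand{\spp}{\mathsf p}
\newcommand{\amb}{\mathrm{amb}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Newton polyhedra and atoms]{Newton polyhedra and the atoms of complete intersections in toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the atomic decomposition of every Hodge-general smooth complete intersection of ample divisors, of dimension at least three, in a smooth projective toric variety. In odd dimension this covers all smooth members. The number of atoms, their ranks and their regularized exponents are given in closed form by the facets of one Newton polyhedron. We show that this decomposition is matched, atom by atom, by a semiorthogonal decomposition of the derived category, as predicted by Kontsevich.

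As an application, we obtain a lattice-polytope criterion for such a variety to be nonruled, and hence nonrational, with no bound on its dimension or Picard number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Katzarkov--Kontsevich--Pantev--Yu~\cite{KKPY} split the cohomology of a smooth projective variety into \emph{Hodge atoms}. These are the generalized eigenspaces of big quantum multiplication by the Euler vector field, at a generic Hodge class. Atoms are additive under blowups, so they obstruct rationality. We list the developments closest to this paper.

\begin{itemize}
\item[1)] In \cite{ACGGKM} and \cite{BGKM}, the authors use torus localization to compute small quantum multiplication for complete intersections in flag varieties and in toric varieties, one family at a time. In \cite{BGKM}, a cyclic determinant certifies that the small spectrum gives the atoms. Together with the fivefold criterion of \cite{CKK}, this proves the nonrationality of all smooth quartic fivefolds and quartic double fivefolds.

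\item[2)] In \cite{Cai,CCKKM,CHL}, the authors extract obstructions from the formal quantum connection in dimension at most four. In \cite{CKPZ}, the rank of an atom is used to prove Shokurov's conjecture on conic bundle threefolds.

\item[3)] Kontsevich has conjectured that the atomic decomposition comes from a semiorthogonal decomposition of the derived category; see problem (2) in \cite[Chapter 1]{CKK}. Sanda--Shamoto~\cite{SS} prove a version for the small quantum connection of Fano complete intersections in projective space. Elagin--Schneider--Shinder~\cite{ESS} construct atomic decompositions for surfaces.
\end{itemize}

Our goal is to treat all complete intersections of ample divisors in smooth toric varieties at once. Throughout, $Y$ is a smooth complex projective toric variety with primitive ray generators $u_1,\dots,u_r\in N$ and invariant divisors $D_1,\dots,D_r$. We fix ample line bundles
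\[
L_j=\cO_Y\Big(\sum_{i=1}^r d_{j,i}D_i\Big),\qquad j=1,\dots,c,\quad c\geq1,
\]
and a smooth zero locus $\iota\colon X\hookrightarrow Y$ of a regular section of $\bigoplus_jL_j$, of dimension $n\geq3$. We call $X$ \emph{Hodge-general} if all its Hodge classes lie in $H^*_\amb(X)=\iota^*H^*(Y)$. By the Lefschetz theorems this is automatic when $n$ is odd.

In the lattice $\widetilde N=N\oplus\Z^c$ consider the vectors
\[
b_i=(u_i,d_{1,i},\dots,d_{c,i})\quad(1\leq i\leq r),\qquad b_{r+j}=(0,e_j)\quad(1\leq j\leq c).
\]
Let $C$ be the cone they span. The \emph{Newton polyhedron} $\Gamma$ is the convex hull of the nonzero lattice points of $C$. A compact facet $\Theta$ of $\Gamma$ has a lattice distance $h_\Theta$ from the origin and a normalized lattice volume $\Vol(\Theta)$. Summing over compact facets, we set
\begin{equation}\label{eq:numbers}
\sv=\sum_\Theta h_\Theta\Vol(\Theta),\qquad \sa=\sum_\Theta\Vol(\Theta),\qquad
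\spp=\chi(Y)-\sv,\qquad \kappa=\chi(Y)-\dim H^*_\amb(X).
\end{equation}
Thus $\sv$ is the volume under the Newton boundary and $\sa$ is its lattice area.

\begin{Mtheorem}[= Theorems~\ref{thm:atoms} and~\ref{thm:exponents}]\label{M:atoms}
Let $X$ be Hodge-general. Its atomic decomposition consists of $\spp$ point atoms and, if $\sv>\kappa$, exactly one further atom $\alpha$. This \emph{residual atom} contains all the vanishing cohomology and has $\rho_\alpha=\sv-\kappa$ Hodge classes.

The Hodge factor of $\alpha$ has unramified exponential type. To obtain its regularized exponents, take $\Vol(\Theta)$ copies of $\frac1{h_\Theta}\Z/\Z$ for each $\Theta$, delete $\kappa$ copies of $0$, and translate by $n/2$.
\end{Mtheorem}

This is a statement about big quantum cohomology. It needs no cyclicity test, and $X$ need not be Fano. The same number $\spp$ appears in the derived category.

\begin{Mtheorem}[= Theorem~\ref{thm:sod}]\label{M:sod}
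For every smooth $X$ as above there is a semiorthogonal decomposition
\[
D^b(\mathrm{Coh}(X))=\langle E_1,\dots,E_{\spp},\cK\rangle,
\]
where the $E_i$ are exceptional objects and $\cK$ is a category of graded matrix factorizations on a minimal model of the total space of $\bigoplus_jL_j^{-1}$. If $X$ is Hodge-general, the Hodge structures of these components are those of the atoms in Theorem~\ref{M:atoms}.
\end{Mtheorem}

The birational application reduces to one inequality between the numbers \eqref{eq:numbers}.

\begin{Mtheorem}[= Theorem~\ref{thm:nonruled}]\label{M:nonruled}
Let $X$ be Hodge-general. If $h^{n-1,1}(X)\neq0$ and $\sa\leq\kappa+1$, then $X$ is not ruled. In particular, $X$ is nonrational.
\end{Mtheorem}

The quartic fivefold of \cite{BGKM} is one case, with $\sa=\kappa=1$. Corollary~\ref{cor:fibrations} gives Fano fibrations of unbounded dimension and Picard number to which the theorem applies. Degeneration methods, such as those of \cite{Hot,BBPZ} for hypersurfaces, give stable irrationality but concern very general members. In odd dimension, Theorem~\ref{M:nonruled} applies to every smooth member.

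Let us also say what we do not prove. Theorem~\ref{M:sod} establishes Kontsevich's prediction at the level of Hodge structures. We do not show that $\cK$ is indecomposable, and we do not compare Euler forms with Stokes data. We do not treat line bundles that are only nef, or even-dimensional members with extra Hodge classes. The inequality in Theorem~\ref{M:nonruled} is sufficient but not necessary for nonrationality; see Example~\ref{ex:23}.

The tools are well established. Relating quantum cohomology to toric birational transformations follows Acosta--Shoemaker~\cite{AS} and Iritani~\cite{IrGlobal}. The Newton filtration is used as by Kouchnirenko~\cite{Kou} and Douai--Sabbah~\cite{DS}. The categorical wall-crossing is that of \cite{BFK,HL}. It extends theorems of Orlov~\cite{Orl}, Kawamata~\cite{Kaw} and Herbst--Walcher~\cite{HW}, and was applied to toric complete intersections by Favero--Kelly~\cite{FK}. Our contribution is to show that one polyhedron controls both sides, including all big quantum deformations, and to deduce the nonruledness criterion.

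\subsection*{This paper is organized as follows}
Section~\ref{sec:toric} collects the combinatorics of $\Gamma$. Section~\ref{sec:quantum} describes the big quantum cohomology of $X$. Section~\ref{sec:atoms} recalls Hodge atoms and proves Theorem~\ref{M:atoms}. Sections~\ref{sec:sod} and~\ref{sec:obstruction} prove Theorems~\ref{M:sod} and~\ref{M:nonruled}. Section~\ref{sec:examples} contains examples, including a comparison with the computer calculations of \cite{BGKM}.

\section{Toric varieties and Newton polyhedra}\label{sec:toric}

\subsection{The cone of a complete intersection}
Let $\Sigma$ be the fan of $Y$. Put $s=r+c$ and $m=\operatorname{rk}\widetilde N=n+2c$, and extend the list of divisor classes by $D_{r+j}=-c_1(L_j)$. There is an exact sequence
\begin{equation}\label{eq:gale}
0\longrightarrow\widetilde N^\vee\xrightarrow{\ (b_i)\ }\Z^s\xrightarrow{\ (D_i)\ }\Pic(Y)\longrightarrow0 .
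\end{equation}
We identify $\beta\in H_2(Y,\Z)$ with the vector $(\beta_i)=(D_i\cdot\beta)\in\Z^s$, so that $\sum_i\beta_ib_i=0$. We write $\beta=\beta^+-\beta^-$ for its decomposition into positive and negative parts. By adjunction, $c_1:=\sum_{i=1}^sD_i$ restricts to $c_1(TX)$.

Let $\NE$ be the monoid of lattice points of the Mori cone of $Y$. Every primitive collection of $\Sigma$ determines a \emph{primitive relation} $\beta\in\NE\setminus\{0\}$, whose positive part is the indicator vector of that collection~\cite{Bat}. Hence
\begin{equation}\label{eq:SR}
H^*(Y,\C)=\operatorname{Sym}H^2(Y,\C)\big/\big(D^{\beta^+}:\beta\text{ primitive}\big).
\end{equation}

Set $S=C\cap\widetilde N$, and write $b(a)=\sum_ia_ib_i$ for $a\in\Z_{\geq0}^s$. Call $a$ \emph{standard} if the $u_i$ with $i\leq r$ and $a_i>0$ span a cone of $\Sigma$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item[(a)] Every element of $S$ is $b(a)$ for a unique standard $a$. Every $a\in\Z^s_{\geq0}$ can be brought to standard form, within $\Z^s_{\geq0}$, by successively subtracting primitive relations.
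\item[(b)] The $b_i$ lying on a proper face of $C$ are linearly independent. In particular, $C$ is strongly convex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\mu,y)\in N_\R^\vee\oplus\R^c$ be a nonzero linear form that is nonnegative on $C$. Then $y_j\geq0$, and $y\neq0$ because $\Sigma$ is complete. So $\mu$ is a point of the polytope of the ample $\R$-divisor $\sum_jy_jL_j$. The form vanishes on $b_i$, for $i\leq r$, exactly when $\mu$ lies on the $i$-th facet of that polytope. The corresponding $u_i$ span a cone of $\Sigma$, so these $b_i$ are independent, even together with all the $b_{r+j}$. This proves (b).

Let $\psi_j$ be the $\Sigma$-piecewise linear function with $\psi_j(u_i)=d_{j,i}$. It is convex, so $C=\{(u,y):y_j\geq\psi_j(u)\text{ for all }j\}$. This set is the support of the unimodular fan whose maximal cones are spanned by all the $b_{r+j}$ and the $b_i$ with $u_i$ in a maximal cone of $\Sigma$. That gives the first part of (a).

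If $a$ is not standard, its support contains a primitive collection, and we may subtract the corresponding relation $\beta$. This preserves $b(a)$. It decreases $\sum_{i\leq r}w_ia_i$ for any fixed ample divisor $\sum_{i\leq r}w_iD_i$. The fibers of $b$ are finite by strong convexity, so the process stops.
\end{proof}

\subsection{The Newton filtration}
The set $C\setminus\Gamma$ is bounded, and the cones over the compact faces of $\Gamma$ subdivide $C$. We call them \emph{Newton cones}. Let $\nu_\Theta$ be the linear form equal to $1$ on the compact facet $\Theta$, and put $\nu=\min_\Theta\nu_\Theta$ on $C$. Then $\nu(b_i)\geq1$, and
\[
\nu(k+k')\geq\nu(k)+\nu(k'),
\]
with equality if and only if $k$ and $k'$ lie in a common Newton cone. For a field $\K$, assigning degree $\nu(k)$ to the monomial $\chi^k$ therefore filters the completed semigroup algebra $\K[[S]]$. We denote the associated graded ring by $\gr\K[S]$.

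For $\theta\in\Q/\Z$, let $\sa_\theta$ be the sum of $\Vol(\Theta)$ over the compact facets with $h_\Theta\theta=0$. Thus $\sa_0=\sa$ and $\sum_\theta\sa_\theta=\sv$. The next lemma is a form of Kouchnirenko's theorem.

\begin{lemma}\label{lem:kouch}
Let $\K\supset\C$ be algebraically closed. Let $\gamma\in(\K^\times)^s$ be such that the monomials $\gamma^\beta$, for $\beta$ in a basis of $H_2(Y,\Z)$, are algebraically independent over $\C$. For a basis $\mu_1,\dots,\mu_m$ of $\widetilde N^\vee$, put
\[
\varphi_l=\sum_{\nu(b_i)=1}\langle\mu_l,b_i\rangle\gamma_i\chi^{b_i},\qquad J=\gr\K[S]/(\varphi_1,\dots,\varphi_m).
\]
Then the part of $J$ in degrees congruent to $\theta$ modulo $\Z$ has dimension $\sa_\theta$. If $f_l\in\K[[S]]$ equals $\varphi_l$ up to terms of degree greater than one, then $\K[[S]]/(f_1,\dots,f_m)$ has dimension $\sv$.
\end{lemma}

\begin{proof}
The spectrum of $\gr\K[S]$ is a union of torus orbits, one for each Newton cone. On the orbit attached to a compact face $\Theta'$, the $\varphi_l$ are the logarithmic derivatives of $F_{\Theta'}=\sum_{b_i\in\Theta'}\gamma_i\chi^{b_i}$. This polynomial is quasi-homogeneous of degree one. So a common zero of the $\varphi_l$ is a singular point of $\{F_{\Theta'}=0\}$. By Bertini's theorem there is none if $\gamma$ lies in a certain dense open set defined over $\C$. That set is invariant under rescaling by the torus, so it contains our $\gamma$. Hence the $\varphi_l$ form a homogeneous system of parameters.

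The ring $\gr\K[S]$ is the toric face ring of a subdivision of a convex cone, so it is Cohen--Macaulay~\cite[Section 4]{Sta}. The $\varphi_l$ are therefore a regular sequence, and $J$ has Hilbert series $(1-T)^m\sum_{k\in S}T^{\nu(k)}$. On the cone over $\Theta$, the function $\nu$ takes values in $\frac1{h_\Theta}\Z$. The number of lattice points there with $\nu=\ell$ is asymptotic to $\Vol(\Theta)\ell^{m-1}/(m-1)!$. Keeping the terms with exponent in $\theta$ and letting $T\to1$ gives $\sa_\theta$.

Since the initial forms of the $f_l$ are a regular sequence, $J$ is the associated graded ring of $\K[[S]]/(f_1,\dots,f_m)$. This gives the last claim.
\end{proof}

\section{Big quantum cohomology via the mirror theorem}\label{sec:quantum}

We write $z$ for the variable of the quantum connection and $\deg$ for half the cohomological degree. Put $H=H^*(Y,\C)$ and $\eta=\prod_jc_1(L_j)$. By hard Lefschetz, $\iota_*$ identifies $H^*_\amb(X)$ with $\eta H$. Hence $\dim H/\eta H=\kappa$. Since $n\geq3$, we also have $H_2(X,\Z)=H_2(Y,\Z)$.

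\subsection{The hypergeometric module}
Choose homogeneous polynomials $p_\alpha\in\operatorname{Sym}H^2(Y,\C)$ that represent a basis of $H$. Introduce variables $t=(t_0,t_\alpha)$ and put
\[
P=t_0+\sum_{\deg p_\alpha\geq2}t_\alpha p_\alpha,\qquad R=\C[[\NE]][[t]],\qquad R\{z\}=\C[z][[\NE]][[t]].
\]
Let $Q^\beta$ be the Novikov monomials and set $q^\beta=(-1)^{\sum_jL_j\cdot\beta}Q^\beta$. The notation $P(D+z\beta)$ means that each divisor class $D$ is replaced by $D+z(D\cdot\beta)$. For $a\in\Z^s_{\geq0}$ define the $H$-valued series
\begin{equation}\label{eq:omega}
\omega_a=\sum_{\beta\in\NE}q^\beta e^{P(D+z\beta)/z}\prod_{i=1}^s\frac{\prod_{k\leq0}(D_i+kz)}{\prod_{k\leq\beta_i-a_i}(D_i+kz)} .
\end{equation}
For a divisor class $D$, let $\xi_D$ multiply the coefficient of $q^\beta$ by $D+z(D\cdot\beta)$, and put $\xi_i=\xi_{D_i}$. These operators commute. If $\epsilon_i$ is the $i$-th unit vector of $\Z^s$, then
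\begin{equation}\label{eq:linear}
\xi_i\omega_a=\omega_{a+\epsilon_i}+a_iz\,\omega_a,\qquad
\sum_i\langle\mu,b_i\rangle\xi_i=0\ \ (\mu\in\widetilde N^\vee_\Q),\qquad
z\partial_{t_\alpha}\omega_a=p_\alpha(\xi)\omega_a .
\end{equation}

\begin{lemma}\label{lem:relation}
If $\beta\in\NE$ and both $a$ and $a+\beta$ lie in $\Z^s_{\geq0}$, then
\[
\omega_{a+\beta}=q^\beta\exp\Big(\frac{P(\xi+z\beta)-P(\xi)}z\Big)\omega_a .
\]
The argument of the exponential is a polynomial in $\xi$ and $z$ without constant term.
\end{lemma}

\begin{proof}
For $\beta'\in\NE$, the coefficients of $q^{\beta+\beta'}$ on the two sides agree by inspection. For $\beta'\notin\NE$, the coefficient on the left is divisible by the product of the $D_i$ with $i\leq r$ and $\beta'_i<0$. This product is zero. Otherwise those rays would lie in a maximal cone $\sigma$. Every nef class is a nonnegative combination of the $D_i$ with $u_i\notin\sigma$, so $\beta'$ would be nonnegative on the nef cone. The last claim holds because $P$ has no linear terms.
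\end{proof}

Let $M$ be the closure of $R\{z\}[\xi]\,\omega_0$ in the $(Q,t)$-adic topology. It contains every $\omega_a$. For a primitive relation $\beta$, Lemma~\ref{lem:relation} gives $\xi^{\beta^+}\omega_0=\omega_{\beta^+}\in q^\beta M$. By \eqref{eq:SR} and completeness, the elements $p_\alpha(\xi)\omega_0$ generate $M$ over $R\{z\}$. Modulo $(Q,t)$ they form a basis of $H$, so $M$ is free of rank $\chi(Y)$.

On $M/zM$ the $\xi_i$ become $R$-linear. So $M/zM$ is a cyclic module over
\begin{equation}\label{eq:B}
B=R[[\delta_1,\dots,\delta_s]]\Big/\Big(\sum_i\langle\mu,b_i\rangle\delta_i,\quad\delta^{\beta^+}-q^\beta e^{\partial_\beta P(\delta)}\delta^{\beta^-}\Big),
\end{equation}
where $\delta_i$ acts as $\xi_i$, the form $\mu$ runs over $\widetilde N^\vee$, and $\beta$ runs over the primitive relations. By \eqref{eq:SR}, the $R$-module $B$ is generated by $\chi(Y)$ elements. Therefore $M/zM\cong B$, and $B$ is free of rank $\chi(Y)$.

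\subsection{The mirror theorem}
Put $\epsilon=\epsilon_{r+1}+\dots+\epsilon_{r+c}$. From \eqref{eq:omega} we get $\omega_\epsilon=(-1)^c\eta I$, where
\[
I=\sum_{\beta\in\NE}Q^\beta e^{P(D+z\beta)/z}\prod_{j=1}^c\prod_{k=1}^{L_j\cdot\beta}\big(c_1(L_j)+kz\big)\prod_{i=1}^r\frac{\prod_{k\leq0}(D_i+kz)}{\prod_{k\leq\beta_i}(D_i+kz)}
\]
is the big $I$-function of $X$. Let $\mathsf L(\tau,z)$ be Givental's fundamental solution of the quantum connection of $X$. For ambient $\tau$, both $\star_\tau$ and $\mathsf L(\tau,z)$ preserve $H^*_\amb(X)$; see \cite[Section 2]{IrPeriods}.

\begin{theorem}[Givental, Brown, Coates--Givental, Ciocan-Fontanine--Kim]\label{thm:mirror}
There are $\tau\in H^*_\amb(X)\otimes R$ and $v\in H^*_\amb(X)\otimes R\{z\}$, with $\tau=\iota^*P(D)$ and $v=1$ at $Q=0$, such that $\iota^*I=\mathsf L(\tau,z)^{-1}v$.
\end{theorem}

This says that $I$ lies on the twisted Lagrangian cone. For $t=0$ it is the toric mirror theorem \cite{Giv,Bro} combined with quantum Lefschetz~\cite{CG}. The factor $e^{P(D+z\beta)/z}$ is allowed by \cite{CFK} and \cite[Theorem 1]{GivRec}.

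The map $\mathsf L^{-1}$ takes $z$ times the quantum connection in the Novikov direction $D$ to $\xi_D$. It takes $\nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star+\Gr$ to $z\partial_z+\Gr-c_1/z$, where $\Gr=\deg-n/2$. Consequently $\iota_*\mathsf L^{-1}$ identifies the ambient quantum $D$-module $H^*_\amb(X)\otimes R\{z\}$ with a module $M_X$ that contains $\omega_\epsilon$ and is stable under the $\xi_i$. Reducing modulo $(Q,t)$ shows that the elements $p_\alpha(\xi)\omega_\epsilon$ generate $M_X$. In particular,
\[
M_X\subset M .
\]
On $M_X/zM_X$, each $\xi_i$ acts as quantum multiplication by an ambient class. By Lemma~\ref{lem:relation} with $a=\epsilon+\beta^-$, these classes satisfy the relations \eqref{eq:B}. We obtain surjections
\begin{equation}\label{eq:sandwich}
B\longrightarrow\big(H^*_\amb(X)\otimes R,\star_\tau\big)\cong M_X/zM_X\longrightarrow\delta^\epsilon B .
\end{equation}
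The first is a ring homomorphism. The second is induced by $M_X\subset M$, and the composite is multiplication by $\delta^\epsilon$.

The divisor equation absorbs the degree-two part of $\tau$ into the Novikov variables. At $Q=0$, the remaining components of $\tau$ are independent linear forms in $t$. So $(Q,\tau)$ is a generic point of the ambient locus.

\subsection{The local factors}
Let $\K$ be an algebraic closure of the fraction field of $R$. Choose $\gamma\in(\K^\times)^s$ with $\gamma^\beta=q^\beta$ for all $\beta\in H_2(Y,\Z)$.

\begin{proposition}\label{prop:B}
We have $B\otimes_R\K=B_0\times\K^{\spp}$. The factor $B_0$ is local of dimension $\sv$, and all $\delta_i$ are nilpotent on it. All $\delta_i$ are invertible on $\K^{\spp}$.
\end{proposition}

\begin{proof}
The expression $\partial_\beta P(\delta)$ is linear in $\beta$. So it equals $\sum_i\beta_ig_i(\delta)$ for polynomials $g_i$ that are linear in $t$ and have no constant term in $\delta$. Put $x_i=\delta_ie^{-g_i(\delta)}$. Up to units, the second set of relations in \eqref{eq:B} becomes $x^{\beta^+}=q^\beta x^{\beta^-}$. By Lemma~\ref{lem:cone}(a), these binomials present $\K[S]$ through $x_i\mapsto\gamma_i\chi^{b_i}$.

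\emph{The points.} A point of $\Spec(B\otimes\K)$ thus gives a point of $\Spec\K[S]$. The $b_i$ with $\delta_i\neq0$ at that point are therefore those on some face of $C$. The linear relations say that $\sum_i\delta_ib_i=0$. By Lemma~\ref{lem:cone}(b), either all $\delta_i$ vanish or none does.

\emph{The factor at $\delta=0$.} It is computed by reducing \eqref{eq:B} modulo a high power of $(\delta)$. So it equals $\K[[\delta]]$ modulo the same relations, that is,
\[
B_0=\K[[S]]/(f_1,\dots,f_m),\qquad f_l=\sum_i\langle\mu_l,b_i\rangle\delta_i .
\]
Since $\delta_i=x_i+O(x^2)$, the series $f_l$ equals $\varphi_l$ up to terms of Newton degree greater than one. Lemma~\ref{lem:kouch} gives $\dim B_0=\sv$. The complementary factor has dimension $\chi(Y)-\sv=\spp$.

\emph{Reducedness.} The previous two steps apply equally to the geometric fiber of $B$ over the generic point of $\{t=0\}$. There the complementary factor is a closed subscheme of the geometric generic fiber of
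\[
\Big\{\delta\in(\C^\times)^s:\sum_i\delta_ib_i=0\Big\}\longrightarrow\Hom\big(H_2(Y,\Z),\C^\times\big),\qquad\delta\longmapsto(\beta\mapsto\delta^\beta).
\]
This is a morphism between smooth complex varieties of equal dimension, so its generic fiber is finite and geometrically reduced. Hence this fiber of $B$ has $\spp+1$ points. The number of geometric points in a fiber is the rank of the trace form, which cannot drop under generization. So $B\otimes\K$ has at least $\spp+1$ points, and its complementary factor is $\K^{\spp}$.
\end{proof}

\section{The atomic decomposition}\label{sec:atoms}

\subsection{Hodge atoms}
We use the formal version of the theory, as in \cite{Cai,CKPZ}. Let $Z$ be a smooth projective variety. Consider its big quantum product at the generic point of the locus of Hodge classes, over an algebraically closed field $\K_Z$. The Hodge group $\Hod$, which is connected and reductive, acts on $H^*(Z)\otimes\K_Z$ by automorphisms of Frobenius algebras. The \emph{atoms} of $Z$ are the generalized eigenspaces of $\Eu\star(-)$. For an atom $\alpha$, the number $\rho_\alpha$ is the dimension of its $\Hod$-invariant part. The coefficient $[t^k]P_\alpha$ of its Hodge polynomial is the dimension of its part of Hodge type $p-q=k$. A \emph{point atom} is an atom of dimension one.

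The atoms are exactly the local factors of the quantum algebra. Indeed, flatness gives $\partial_\phi(\Eu\star)=\phi\star+[\phi\star,\Gr]$ for every Hodge class $\phi$. Take the trace on a local factor where $\Eu\star$ has eigenvalue $\lambda$. This shows that $\partial_\phi\lambda$ is the eigenvalue of $\phi\star$ there. Idempotents are fixed by the connected group $\Hod$, so Hodge classes separate the local factors. Different factors therefore have different $\lambda$.

Over $\K_Z((z))$, the connection $\nabla_{z\partial_z}$ splits canonically according to these eigenvalues. The $\Hod$-invariant part of the summand of $\alpha$ is its \emph{Hodge factor}. It has \emph{unramified exponential type} if $\nabla_{z\partial_z}+\lambda/z$ is regular singular on it. In that case its \emph{regularized exponents} are the negatives of the residue eigenvalues, taken modulo $\Z$.

\begin{theorem}\label{thm:atoms}
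Let $X$ be Hodge-general. Then $X$ has $\spp$ point atoms and, if $\sv>\kappa$, exactly one further atom $\alpha$. It satisfies $\rho_\alpha=\sv-\kappa$ and contains $H^*_\amb(X)^\perp$.
\end{theorem}

\begin{proof}
The element $\delta^\epsilon$ is invertible on $\K^{\spp}$. By \eqref{eq:sandwich} and Proposition~\ref{prop:B}, the ambient quantum algebra is the product of $\K^{\spp}$ and a quotient of $B_0$. That quotient is local or zero, and has dimension $\dim H^*_\amb(X)-\spp=\sv-\kappa$. The ambient algebra is the $\Hod$-invariant part of the full algebra, so both have the same idempotents.

Consider a local factor of the full algebra whose invariant part has dimension one. Its socle is a line on which the invariant Frobenius trace is nonzero. So $\Hod$ acts trivially on the socle, and the socle is spanned by the unit. The factor is then one-dimensional. Thus the $\spp$ factors are ambient point atoms, and their orthogonal complement contains $H^*_\amb(X)^\perp$.
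\end{proof}

\subsection{Quantum differential equation}
On $M[z^{-1}]$ consider the $R$-linear operator
\[
\nabla=z\partial_z+\deg-\frac{c_1-t_0}z .
\]
On $M_X$ it corresponds to $\nabla_{z\partial_z}+t_0/z+n/2+c$. Give $z$ degree $1$, give $q^\beta$ degree $c_1\cdot\beta$, give $t_0$ degree $1$, and give $t_\alpha$ degree $1-\deg p_\alpha$. Then $\omega_a$ is homogeneous of degree $|a|=\sum_ia_i$. By \eqref{eq:linear},
\begin{equation}\label{eq:nabla}
\nabla\omega_a=|a|\,\omega_a-\frac1z\sum_i\xi_i\omega_a-\frac1z\sum_{\deg p_\alpha\geq2}(1-\deg p_\alpha)\,t_\alpha\,p_\alpha(\xi)\omega_a .
\end{equation}

The derivations of $R$ extend to $\K$. By the formal splitting lemma, the factor $B_0$ lifts to a direct summand $\cM$ of $M\otimes\K[[z]]$, of rank $\sv$. It consists of the elements on which the powers of $\xi_{r+1}$ tend to zero $z$-adically. So $\cM$ is stable under the $\xi_i$ and under $z\nabla$. We keep the notation $\omega_a$ for the projections to $\cM$.

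\begin{proposition}\label{prop:residues}
The operator $\nabla$ is regular singular on $\cM[z^{-1}]$. Exactly $\sa_\theta$ of its residue eigenvalues lie in the class $\theta\in\Q/\Z$.
\end{proposition}

\begin{proof}
Let $F^\ell\subset\cM$ be the $\K[[z]]$-span of the elements $z^j\omega_a$ with $j\geq0$ and $j+\nu(b(a))\geq\ell$. The jumps of this filtration have bounded denominators, and $F^0=\cM$. By \eqref{eq:linear}, both $z$ and $\xi_i$ map $F^\ell$ into $F^{\ell+1}$. The $\xi_i$ are nilpotent modulo $z$, and $\nu(b(a))$ is at most a constant times $|a|$. Hence $F^\ell$ tends to zero $z$-adically. Put $G^\ell=F^\ell/F^{>\ell}$ and $G=\bigoplus_\ell G^\ell$.

\emph{The size of $G$.} By Lemmas~\ref{lem:relation} and~\ref{lem:cone}(a), the class of $\gamma^{-a}\omega_a$ in $G^{\nu(b(a))}$ depends only on $b(a)$. Sending $\chi^{b(a)}$ to this class defines a graded linear surjection $\gr\K[S]\to G/zG$. By \eqref{eq:linear},
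\[
\sum_i\langle\mu_l,b_i\rangle\,\omega_{a+\epsilon_i}=-z\langle\mu_l,b(a)\rangle\,\omega_a ,
\]
so the surjection kills $\varphi_l\chi^{b(a)}$. Thus $G/zG$ is a quotient of the ring $J$ of Lemma~\ref{lem:kouch}. It follows that $\dim G^\ell\leq\sa_{\ell+\Z}$.

Since $J$ is finite-dimensional, we have $F^{\ell+1}=zF^\ell+F^{>\ell+1}$ for all large $\ell$. Iterating, and using that the filtration tends to zero, we get $F^{\ell+1}=zF^\ell$ for all large $\ell$. Fix such an $\ell$. The space $F^\ell/zF^\ell$ has dimension $\sv=\sum_\theta\sa_\theta$ and is filtered by the $G^{\ell'}$ with $\ell\leq\ell'<\ell+1$. Therefore $\dim G^{\ell'}=\sa_{\ell'+\Z}$ for these $\ell'$.

\emph{The action of $\nabla$.} For large $\ell$, the lattice $F^\ell$ contains every $z^j\omega_a$ with $j\in\Z$ and $j+\nu(b(a))\geq\ell$. Take such an element with $j+\nu(b(a))=\ell$. Choose a compact facet $\Theta$ whose cone contains $b(a)$. By \eqref{eq:linear} we have $\sum_i\xi_i=\sum_i(1-\nu_\Theta(b_i))\xi_i$. The last sum in \eqref{eq:nabla} raises the filtration, so
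\[
\nabla(z^j\omega_a)\equiv\ell\,z^j\omega_a-\sum_i\big(1-\nu_\Theta(b_i)\big)z^{j-1}\omega_{a+\epsilon_i}\pmod{F^{>\ell}} .
\]
In particular $\nabla$ preserves the lattice $F^\ell$, so it is regular singular.

Suppose that the $i$-th term on the right is nonzero in $G^\ell$. Then $\nu(b_i)=1$, and $b_i$ and $b(a)$ lie in a common Newton cone. Also $\nu_\Theta(b_i)\neq1$, so $b_i$ is not in the cone over $\Theta$. The smallest Newton cone containing $b(a)+b_i$ is therefore strictly larger than the one containing $b(a)$. This shows that $\nabla-\ell$ is nilpotent on $G^\ell$, which proves the proposition.
\end{proof}

\begin{theorem}\label{thm:exponents}
Let $X$ be Hodge-general. The Hodge factor of its residual atom has unramified exponential type. The class $\theta+n/2$ occurs among its regularized exponents with multiplicity $\sa_\theta$ for $\theta\neq0$, and with multiplicity $\sa-\kappa$ for $\theta=0$.
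\end{theorem}

\begin{proof}
For $\beta\neq0$ all the degrees $L_j\cdot\beta$ are positive. So the coefficient of $q^\beta$ in $\omega_0$ is divisible by $\eta$. Reduction modulo $\eta H$ therefore maps $M$ onto
\[
\overline M=e^{P(D)/z}\,(H/\eta H)\otimes R\{z\},
\]
and it kills $M_X$. Comparing ranks, the sequence $0\to M_X\to M\to\overline M\to0$ becomes exact over $\K((z))$.

The $\xi_i$ are nilpotent on $\overline M/z\overline M$. So $\overline M\otimes\K((z))$ is a quotient of $\cM[z^{-1}]$, and the kernel is the Hodge factor of the residual atom. Take the basis $e^{P(D)/z}z^{-\deg\phi}\phi$, where $\phi$ runs over a homogeneous basis of $H/\eta H$. In this basis $\nabla$ is regular with nilpotent residue. So the quotient accounts for $\kappa$ residue eigenvalues in the class $0$. Now apply Proposition~\ref{prop:residues}, subtract $n/2+c$, change sign, and use $\sa_{-\theta}=\sa_\theta$.
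\end{proof}

\section{Semiorthogonal decompositions}\label{sec:sod}

\subsection{Wall-crossing}
Let $T$ be a torus, and let $T\times\Gm$ act diagonally on an affine space $\mathbb A$. Denote the $T$-weights by $\chi_i$ and put $K=-\sum_i\chi_i$. Let $w$ be a $T$-invariant polynomial of $\Gm$-weight one. Call a real character $\theta$ of $T$ \emph{generic} if it lies in no proper subspace spanned by weights. For generic $\theta$ with semistable locus $\mathbb A_\theta$, define
\[
\cD(\theta)=D\big(\mathrm{coh}[\mathbb A_\theta/(T\times\Gm)],w\big),\qquad
\mathsf n(\theta)=\sum_{\mathsf B}\big|\det(\chi_i)_{i\in\mathsf B}\big| .
\]
The first is the derived category of factorizations of $w$. The sum runs over the index sets $\mathsf B$ whose weights form a real basis and span a cone containing $\theta$. If $T$ is trivial, then $\mathsf n=1$.

Let $\lambda$ be a primitive cocharacter whose orthogonal $\lambda^\perp$ is spanned by weights. Let $\theta_0$ be a general point of $\lambda^\perp$. Let $\theta_\pm$ be nearby generic characters with $\pm\langle\lambda,\theta_\pm\rangle>0$, and put $\mu=-\langle\lambda,K\rangle$. The fixed subspace $\mathbb A^\lambda$, with the torus $T/\lambda$ and the restriction of $w$, defines $\cD^\lambda(\theta_0)$ and $\mathsf n^\lambda(\theta_0)$.

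\begin{theorem}[{\cite[Theorem 3.5.2]{BFK}}]\label{thm:BFK}
If $\mu\geq0$, then $\cD(\theta_+)$ has a semiorthogonal decomposition into $\mu$ copies of $\cD^\lambda(\theta_0)$ and one copy of $\cD(\theta_-)$.
\end{theorem}

The numbers $\mathsf n$ satisfy the same recursion. The bases counted for $\theta_\pm$ but not for $\theta_\mp$ are the sets $\mathsf B_0\cup\{i\}$, where $\mathsf B_0$ is counted in $\mathsf n^\lambda(\theta_0)$ and $\pm\langle\lambda,\chi_i\rangle>0$. Adding $i$ multiplies the absolute value of the determinant by $|\langle\lambda,\chi_i\rangle|$. Hence
\begin{equation}\label{eq:count}
\mathsf n(\theta_+)=\mu\,\mathsf n^\lambda(\theta_0)+\mathsf n(\theta_-).
\end{equation}

After a small perturbation of $\theta$, the ray $\theta+\R_{\geq0}K$ meets the hyperplanes spanned by weights only at general points. At each crossing it passes from $\theta_+$ to $\theta_-$ with $\mu>0$. We denote by $\theta_\infty$ a point of the ray beyond the last crossing.

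\begin{lemma}\label{lem:proper}
If every $T$-invariant polynomial on $\mathbb A$ is constant, then $\cD(\theta)$ has a full exceptional collection of length $\mathsf n(\theta)$.
\end{lemma}

\begin{proof}
The hypothesis forces $w=0$. We argue by induction on $\dim T$. If $T$ is trivial, then $\mathbb A$ is a point and $\cD(\theta)$ is the derived category of a point. Otherwise we may assume $\mathbb A_\theta\neq\emptyset$. The weights lie in an open half-space, and $K$ lies in the opposite one. So $\mathbb A_{\theta_\infty}=\emptyset$ and $\mathsf n(\theta_\infty)=0$. The hypothesis passes to every $\mathbb A^\lambda$. Apply Theorem~\ref{thm:BFK} and \eqref{eq:count} along the ray.
\end{proof}

\subsection{The residual category}
Now take $T=\Hom(\Pic(Y),\Gm)$ acting on $\mathbb A=\C^s$ with weights $D_1,\dots,D_s$. Let $\Gm$ act with weight one on the last $c$ coordinates $y_1,\dots,y_c$ and trivially on the others. Put $w=\sum_jy_jF_j$, where $F_1,\dots,F_c$ are the equations of $X$ in Cox coordinates.

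Let $\theta$ be a general ample class. Then $\mathbb A_\theta/T$ is the total space of $\bigoplus_jL_j^{-1}$. The stack $[\mathbb A_{\theta_\infty}/T]$ has nef canonical class, so it is a minimal model of this total space. We define
\[
\cK=\cD(\theta_\infty).
\]
Any two chambers containing $K$ in their closure are joined through walls with $\mu=0$. So $\cK$ is independent of $\theta$ up to equivalence.

The \emph{Hodge structure} of a semiorthogonal component of $D^b(\mathrm{Coh}(X))$ is the image of its projection functor acting on $H^*(X,\Q)$, viewed as a representation of $\Hod$.

\begin{theorem}\label{thm:sod}
There is a semiorthogonal decomposition $D^b(\mathrm{Coh}(X))=\langle E_1,\dots,E_{\spp},\cK\rangle$ with exceptional objects $E_i$. If $X$ is Hodge-general, the Hodge structure of $\cK$ is that of the residual atom, and it is zero if there is no residual atom.
\end{theorem}

\begin{proof}
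By the theorem of Isik and Shipman \cite{Isi,Shi}, we have $D^b(\mathrm{Coh}(X))\simeq\cD(\theta)$.

We claim that no $\mathbb A^\lambda$ carries a nonconstant invariant. By \eqref{eq:gale}, such an invariant would give a nonzero linear form that is nonnegative on $C$ and vanishes on all $b_i$ with $\langle\lambda,D_i\rangle\neq0$. These $b_i$ would lie on a proper face of $C$. But they satisfy $\sum_i\langle\lambda,D_i\rangle b_i=0$, contradicting Lemma~\ref{lem:cone}(b).

By Theorem~\ref{thm:BFK}, Lemma~\ref{lem:proper} and \eqref{eq:count}, the complement of $\cK$ in $\cD(\theta)$ is generated by an exceptional collection of length $\mathsf n(\theta)-\mathsf n(\theta_\infty)$. The bases counted in $\mathsf n(\theta)$ are the complements in $\{1,\dots,r\}$ of the maximal cones of $\Sigma$. They are unimodular, so $\mathsf n(\theta)=\chi(Y)$.

To compute $\mathsf n(\theta_\infty)$, we use Gale duality for \eqref{eq:gale}. It gives $|\det(D_i)_{i\in\mathsf B}|=|\det(b_i)_{i\notin\mathsf B}|$. It also identifies the complements of the bases counted for a generic class $\sum_ig_iD_i$ with the maximal cones of the regular triangulation of $C$ with heights $g_i$. Up to scaling, $\theta_\infty$ is a small perturbation of $K$, whose heights are all $-1$. The maximal cells for these heights are cut out by the linear forms that are at least $1$ on all $b_i$. They are therefore the compact facets of $\Gamma$. A small perturbation triangulates each of these facets using the $b_i$ that lie on it. Hence $\mathsf n(\theta_\infty)=\sum_\Theta h_\Theta\Vol(\Theta)=\sv$, and the collection has length $\spp$.

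Each $E_i$ contributes a trivial representation of $\Hod$. So the Hodge structure of $\cK$ is $H^*(X,\Q)$ with $\spp$ trivial summands removed. By Theorem~\ref{thm:atoms}, so is the residual atom.
\end{proof}

\section{Obstructions to rationality}\label{sec:obstruction}

We use the decomposition theorems in the following form. The blowup statement is \cite[Theorem 5.18]{IrBlow}, whose Hodge equivariance is proved in \cite{IrNotes}. The statement for $\PP^1$ is a case of \cite{IK}; see also \cite[Section 4]{KKPY}.

\begin{theorem}[Iritani, Iritani--Koto]\label{thm:blowup}
The atoms of the blowup of $W$ along a smooth center $Z$ of codimension $k$ are those of $W$ together with $k-1$ copies of those of $Z$. The atoms of $Z\times\PP^1$ are two copies of those of $Z$. After extension of the coefficient fields, these identifications respect the action of $\Hod$ and the formal connections $\nabla_{z\partial_z}$.
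\end{theorem}

\begin{definition}
Fix $n\geq3$. An atom $\alpha$ is \emph{$n$-nonresonant} if $[t^{n-2}]P_\alpha>0$ and its Hodge factor has unramified exponential type, with at most one regularized exponent in $n/2+\Z$.
\end{definition}

As in the fivefold criterion of \cite{CKK}, the key observation is that holomorphic top forms lie in the same atom as the point class. Using exponents in place of ranks lets us avoid minimal models of the centers, so their dimension plays no role.

\begin{lemma}\label{lem:centers}
A smooth projective variety of dimension at most $n-2$ has no $n$-nonresonant atom.
\end{lemma}

\begin{proof}
Let $\alpha$ be such an atom of a connected variety $Z$. Since $[t^{n-2}]P_\alpha>0$, we have $\dim Z=n-2$ and $H^0(Z,K_Z)\neq0$. So $Z$ is not uniruled. For $\beta\neq0$, every evaluation map on the space of genus-zero stable maps of class $\beta$ then has image in a proper closed subset. The virtual class is an algebraic cycle. The point class $\pt$ and all holomorphic top forms pull back to zero on resolutions of its components. So all invariants of nonzero degree with one of these insertions vanish.

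The Poincar\'e pairing is nondegenerate on $\alpha$. Choose $\sigma,\sigma'\in\alpha$ of Hodge types $(n-2,0)$ and $(0,n-2)$ with $\int_Z\sigma\cup\sigma'=1$. Then $\sigma\star\sigma'=\sigma\cup\sigma'=\pt$, so $\pt\in\alpha$. Moreover $\Eu\star\pt=\lambda\,\pt$, where $\lambda$ is the coordinate of the unit, and $\Gr\,\pt=\frac{n-2}2\pt$. The constant section $\pt$ therefore spans a submodule of the Hodge factor of $\alpha$, with exponent in $n/2+\Z$.

The Hodge factor is the direct sum of its parts with a given exponent modulo $\Z$. It carries the nondegenerate flat pairing $\int_Zf(-z)\cup g(z)$, under which the part with exponent $\theta$ pairs only with the part with exponent $-\theta$. The pairing is thus nondegenerate on the part with exponent $n/2$. That part contains $\pt$, which is isotropic because $\dim Z>0$. So it has rank at least two, a contradiction.
\end{proof}

\begin{theorem}\label{thm:nonruled}
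Let $X$ be Hodge-general, with $h^{n-1,1}(X)\neq0$ and $\sa\leq\kappa+1$. Then $X$ is not ruled.
\end{theorem}

\begin{proof}
Consider the number of $n$-nonresonant atoms of a smooth projective $n$-fold. By Theorem~\ref{thm:blowup}, Lemma~\ref{lem:centers} and weak factorization~\cite{AKMW}, it is a birational invariant. It is even for $Z\times\PP^1$.

By Theorem~\ref{thm:atoms}, the residual atom of $X$ contains $H^{n-1,1}(X)$, and all other atoms are point atoms. By Theorem~\ref{thm:exponents}, the residual atom has $\sa-\kappa\leq1$ exponents in $n/2+\Z$. So for $X$ the number equals one.
\end{proof}

Atoms were used earlier to obstruct ruledness by Zhang, for the very general cubic fourfold; see the account in \cite{Fia}.

\section{Examples}\label{sec:examples}

\begin{example}[Hypersurfaces in projective space]
Let $X\subset\PP^{n+1}$ have degree $d\leq n+1$, and put $g=\gcd(d,n+2)$. The only relation is $b_1+\dots+b_{n+2}=d\,b_{n+3}$. There is one compact facet, with vertices $b_1,\dots,b_{n+2}$. It has $h_\Theta=d/g$ and $\Vol(\Theta)=g$. Thus
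\[
\sv=d,\qquad\sa=g,\qquad\kappa=1,\qquad\spp=n+2-d,\qquad\rho_\alpha=d-1 .
\]
Here Theorem~\ref{M:sod} specializes to Orlov's decomposition~\cite{Orl}. For the quartic fivefold we get three point atoms and the exponents $0,\frac14,\frac34$. This agrees modulo $\Z$ with the output $-1,-\frac74,-\frac14$ in \cite[Section 5]{BGKM}.
\end{example}

\begin{example}[Intersection of a quadric and a cubic]\label{ex:23}
Let $X\subset\PP^{r-1}$ have type $(2,3)$, with $r\geq6$. The relation is $b_1+\dots+b_r=2b_{r+1}+3b_{r+2}$. There are two compact facets, obtained by omitting $b_{r+1}$ or $b_{r+2}$. They contribute $2$ and $3$ to $\sv$. The form $\nu_\Theta$ takes the values $(r-3)/2$ and $(r-2)/3$ on the omitted vectors. Hence $\sv=5$, $\kappa=2$, $\spp=r-5$ and $\rho_\alpha=3$.

In $\PP^5$ the lattice distances are $2$ and $3$, and the exponents are $0,\frac16,\frac56$. In $\PP^7$ the distances are $2$ and $1$, and the exponents are $0,\frac12,\frac12$. Both agree with \cite[Section 5]{BGKM}. In the second case $\sa=\kappa+2$, so Theorem~\ref{M:nonruled} does not apply, although $X$ is nonrational by \cite{CKK}.
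\end{example}

We end with families of arbitrarily large Picard number.

\begin{corollary}\label{cor:fibrations}
Let $(k+1)/2<d\leq k$ with $\gcd(d,k+1)=1$. Let $Z$ be a smooth projective toric variety with $1\leq\dim Z\leq k+1$. Let $A$ be an ample divisor on $Z$ such that $dK_Z+(k+1)A$ is nef. Then every smooth Hodge-general divisor
\[
X\in|\cO(d)\boxtimes\cO(A)|\quad\text{on }\ \PP^k\times Z
\]
of dimension at least three is nonruled. In particular, if $k+\dim Z$ is even and at least four, every smooth member is nonrational.
\end{corollary}

\begin{proof}
Write $b_0,\dots,b_k$ for the vectors coming from $\PP^k$, and $e=(0,1)$. Then $b_0+\dots+b_k=d\,e$. For a maximal cone $\sigma$ of the fan of $Z$, let $\Theta_\sigma$ be the simplex with vertices $b_0,\dots,b_k$ and the $b_i$ coming from $\sigma$. The cones over the $\Theta_\sigma$ subdivide $C$, and each has index $d$.

Let $\nu_\sigma$ be the linear form equal to $1$ on $\Theta_\sigma$. Then $\nu_\sigma(e)=(k+1)/d>1$. For the rays of $Z$, the numbers $\nu_\sigma(b_i)-1$ are the coefficients of the invariant representative of $K_Z+\frac{k+1}dA$ that vanishes on $\sigma$. They are nonnegative by nefness. So the $\Theta_\sigma$ triangulate the compact boundary of $\Gamma$. Each has lattice distance $d$, by coprimality, and hence volume one. We obtain
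\[
\sv=d\,\chi(Z),\qquad\sa=\chi(Z),\qquad\spp=(k+1-d)\chi(Z).
\]

By hard Lefschetz, $\kappa$ is the Betti number of $\PP^k\times Z$ in degree $2\lfloor(k+\dim Z)/2\rfloor$. It equals $\chi(Z)$ if $\dim Z\leq k$, and $\chi(Z)-1$ if $\dim Z=k+1$. So $\sa\leq\kappa+1$.

It remains to check that $h^{n-1,1}(X)\neq0$. Let $\Delta$ be the polytope of $X$, and let $l^*$ count interior lattice points. Since $l^*(\Delta)=0$, the formulas of Danilov--Khovanskii~\cite{DK} give $h^{n-1,1}(X)=l^*(2\Delta)-\sum_Fl^*(F)$, where $F$ runs over the facets of $\Delta$. Explicitly,
\[
h^{n-1,1}(X)=\binom{2d-1}kh^0(K_Z+2A)-(k+1)\binom{d-1}{k-1}h^0(K_Z+A).
\]
The divisor $K_Z+2A$ is ample, so it has sections, and $h^0(K_Z+2A)>h^0(K_Z+A)$. If $d<k$, the second term vanishes and the first is positive. If $d=k$, then $k\geq2$ and $\binom{2k-1}k\geq k+1$. In both cases $h^{n-1,1}(X)>0$, and Theorem~\ref{thm:nonruled} applies.
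\end{proof}

For instance, take $k=4$ and $d=3$, with $Z=(\PP^1)^4$ and $A=\cO(2,2,2,2)$. Every smooth divisor of multidegree $(3,2,2,2,2)$ in $\PP^4\times(\PP^1)^4$ is a nonrational sevenfold, fibered in cubic threefolds. It has $32$ point atoms and one residual atom, with $\rho_\alpha=32$.

\end{document}
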